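\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools}
\usepackage{hyperref}

\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{theorem}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\newtheorem{quest}[prop]{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\C}{\mathcal C}
\newcommand{\G}{\mathcal G}
\newcommand{\SW}{\operatorname{SW}}

\begin{document}
\title{Trees of 4-balls and the classification of exotic $\R^4$'s}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the complexity of deciding whether two exotic $\R^4$'s are diffeomorphic. We show that this relation is complete analytic, and in particular not Borel. We also show that every Borel equivalence relation that is classifiable by countable structures reduces to it. Topologically, our examples are boundary sums of 4-balls along a tree. Smoothly, they retain information about the tree, which we recover from the divisibility of Seiberg--Witten invariants.
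\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

The theorems of Freedman \cite{Freedman} and Donaldson \cite{Donaldson} together imply that $\R^4$ carries an exotic smooth structure. Gompf \cite{Gompf85} found infinitely many such structures, Taubes \cite{Taubes87} found a continuum of them, and De Michelis and Freedman \cite{DF} found a continuum among the open subsets of the standard $\R^4$. Knowing how many there are does not tell us whether they can be classified. For instance, a single real number could in principle be a complete invariant.

Descriptive set theory gives a way to compare classification problems \cite{FS89, Gao}. An equivalence relation $E$ on a standard Borel space \textit{reduces} to another one, $E'$, if there is a Borel map $f$ such that $xEy$ holds exactly when $f(x)E'f(y)$. It is \textit{classifiable by countable structures} if it reduces to isomorphism of countable graphs. Smooth manifolds, coded by countable atlases, form a standard Borel space, on which diffeomorphism is an analytic relation. We study the following problem, which is discussed by Bergfalk and Smythe in \cite{BS}.

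\begin{quest}\label{Q}
How complex is the diffeomorphism relation on exotic $\R^4$'s?
\end{quest}

The best lower bound known to us is due to Gompf and Panagiotopoulos and is reported in \cite{BS}: eventual equality of binary sequences, denoted $E_0$, reduces to this relation. For the smooth structures on a different topological 4-manifold, they also reduce $=^+$, which is equality of countable sets of reals. Both $E_0$ and $=^+$ are Borel relations, so these results leave open whether diffeomorphism of exotic $\R^4$'s is Borel. Our first theorem settles this.

\begin{theorem}\label{thm1}
There is a Borel map assigning to each linear order $L$ on $\N$ two exotic $\R^4$'s, which are diffeomorphic if and only if $L$ is not a well-order. Thus diffeomorphism of exotic $\R^4$'s is complete analytic, and is not Borel.
\end{theorem}

In particular, there is no complete system of invariants for exotic $\R^4$'s that can be both computed and compared in a Borel way. Our second theorem replaces $E_0$ by a much larger class of relations.

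\begin{theorem}\label{thm2}
Every Borel equivalence relation that is classifiable by countable structures reduces to diffeomorphism of exotic $\R^4$'s.
\end{theorem}

This class contains all Borel equivalence relations with countable classes, the relation $=^+$, and all of its transfinite iterates from \cite{FS89}. We do not prove that isomorphism of all countable graphs, which is not Borel, reduces as well. That part of Question~\ref{Q} remains open (see Question~\ref{Q1}).

\subsection{Labeled trees}
Both theorems come from one construction. By a \textit{labeled tree} we mean a countable rooted tree whose edges are labeled by natural numbers. It is \textit{well-founded} if it has no infinite branch. An \textit{$\ell$-child} of a node is a child joined to it by an edge labeled $\ell$.

\begin{defn}\label{def:prec}
Let $\Lambda$ be a well-founded labeled tree, and let $A$ be a finite set of nodes of a labeled tree $\Gamma$. We define $\Lambda\preceq A$ by recursion on the rank of $\Lambda$. It means that $A$ is nonempty, and that whenever $\Lambda'$ is the subtree at an $\ell$-child of the root of $\Lambda$, there is a finite set $A'$ of $\ell$-children of elements of $A$ with $\Lambda'\preceq A'$. We write $\Lambda\preceq\Gamma$ when $A$ consists of the root of $\Gamma$.
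\end{defn}

\begin{theorem}\label{thm3}
There is a Borel map assigning to each labeled tree $\Gamma$ an exotic $\R^4$, denoted $R_\Gamma$, with the following properties.
\begin{enumerate}
\item If $\Gamma$ and $\Gamma'$ are isomorphic, then $R_\Gamma\cong R_{\Gamma'}$.
\item If $\Gamma$ is well-founded and $R_\Gamma$ embeds smoothly in $R_{\Gamma'}$, with either orientation, then $\Gamma\preceq\Gamma'$.
\end{enumerate}
Moreover, every $R_\Gamma$ embeds smoothly in $\CP^2$.
\end{theorem}

Since the obstruction in (2) applies to embeddings, it passes to other manifolds.

\begin{cor}\label{cor1}
Theorems~\ref{thm1} and~\ref{thm2} hold for the smooth structures on any nonempty connected open subset of $\R^4$.
\end{cor}

\subsection{Topological and smooth splittings}
Our construction has a parallel in work of Nersisyan \cite{Nersisyan}. He kills the fundamental group of the complement of a link of Mazur manifolds while keeping a Floer cobordism map injective. The link then splits topologically, although gauge theory still passes from one side to the other. We produce the same effect along every edge of an infinite tree. Control of a fundamental group shows that $R_\Gamma$ falls apart topologically into 4-balls, while Seiberg--Witten invariants pass from each ball to the next.

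Each ball contains a null-homologous torus, and we surger some of these tori so as to multiply Seiberg--Witten invariants by a prime. The balls are linked so that if one of them contributes to an invariant, then so must one ball out of each of infinitely many pairs attached to it. Property (1) requires that these pairs can be permuted freely. We arrange this by attaching them along parallel circles, which creates second homology. We then remove that homology by deleting topological planes, chosen to miss the smooth surfaces that our argument needs.

Several ingredients are borrowed. The pieces $U_p$ of Section~\ref{sec:pieces} are modeled on Gompf's infinite order corks \cite{Gompf17}, and the closed manifold containing them is an instance of Fintushel--Stern link surgery \cite{FS98}. Deleting a topological sphere from $\CP^2$, and using the trace of a topologically slice knot, are standard ways to make exotic $\R^4$'s \cite[Section~9.4]{GS}. Invariants of ends built from Floer maps were introduced by Gadgil \cite{Gadgil} and developed by Eli, Hom, and Lidman \cite{EHL}. The idea of recording a tree through divisibility by primes comes from the work of Hjorth \cite{Hjorth} and Downey--Montalb\'an \cite{DM} on torsion-free abelian groups.

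\medskip
\textbf{Conventions.} Manifolds and embeddings are smooth and oriented unless we say otherwise, and $\cong$ denotes an orientation-preserving diffeomorphism. Embedded tori have trivial normal bundle. A closed surface is \textit{essential} if its real homology class is nonzero. A 4-manifold is \textit{admissible} if it is closed and connected and has $b^+>1$.

\medskip
\textbf{Organization.} Section~\ref{sec:SW} recalls the gauge theory we use and defines our invariants. Section~\ref{sec:pieces} describes the compact pieces, and Section~\ref{sec:R} assembles them into $R_\Gamma$. Theorem~\ref{thm3} is proved in Section~\ref{sec:recover}, and the remaining results in Section~\ref{sec:complexity}. Section~\ref{sec:questions} lists some open questions.

\section{Seiberg--Witten invariants and tori}\label{sec:SW}

\subsection{Closed 4-manifolds}
For admissible $X$, we write
$$\SW_X=\sum_{\mathfrak s}\operatorname{sw}(\mathfrak s)\,e^{c_1(\mathfrak s)}\in\Z[H^2(X;\R)],$$
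where $\mathfrak s$ runs over the spin$^c$ structures with zero-dimensional moduli space. This is well defined up to sign. We use the following facts.

\begin{enumerate}
\item[(S1)] If $X$ is symplectic, then some coefficient of $\SW_X$ is $\pm1$ \cite{Taubes94, Taubes95}.
\item[(S2)] Every class in the support of $\SW_X$ vanishes on every torus of square zero. If $X$ contains an essential sphere of square zero, then $\SW_X=0$ \cite{KM, FS95}.
\item[(S3)] Let $X^\circ$ be compact and connected, with boundary $T^3$ and $b^+>1$. For a primitive class $\gamma\in H_1(T^3)$, let $X(\gamma)$ be the filling by $T^2\times D^2$ that kills $\gamma$. Let $S(\gamma)$ be the image of $\SW_{X(\gamma)}$ in $\Z[H^2(X^\circ;\R)]$. If $\gamma=a\gamma'+b\gamma''$, then
$$S(\gamma)=\pm a\,S(\gamma')\pm b\,S(\gamma'').$$
\end{enumerate}

The last statement is the formula of Morgan, Mrowka, and Szab\'o \cite{MMS}, summed over the spin$^c$ structures on $X^\circ$ with a given real Chern class. The kernel of $H^2(X(\gamma);\R)\to H^2(X^\circ;\R)$ is spanned by the dual of the core torus. Hence $S(\gamma)$ and $\SW_{X(\gamma)}$ have the same nonzero coefficients if the core is null-homologous. By (S2), the same is true if the core meets another torus transversely in one point.

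A \textit{torus sum} of $X$ and $X'$ along tori $F$ and $F'$ is obtained by gluing their exteriors so that the meridians are identified.

\begin{lem}\label{lem:sum}
Let $X''$ be a torus sum of admissible manifolds $X$ and $X'$ along essential tori. Then $X''$ is admissible, and essential surfaces in $X\setminus F$ or $X'\setminus F'$ remain essential in $X''$. If $\SW_X$ and $\SW_{X'}$ are nonzero modulo a prime $q$, then so is $\SW_{X''}$.
\end{lem}

\begin{proof}
Each exterior has $b^+\geq1$, so $X''$ is admissible. Two real classes on $X$ and $X'$ with the same value on $F$ and $F'$ agree on the separating $T^3$, and so they glue to a class on $X''$. This proves the second claim. It also shows that some class on $X''$ is nonzero on this $T^3$.

We may therefore apply Taubes's product formula \cite[Theorem~1.1]{Taubes01}. It associates to each side of such a $T^3$ a formal series in the second homology of that side. Up to sign and Poincar\'e duality, the invariant of the closed manifold is the product of the images of the two series. The series of $T^2\times D^2$ is $\pm(\tau-\tau^{-1})^{-1}$, where $\tau$ corresponds to the core. Put
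$$V=\bigl(H_2(X;\R)\oplus H_2(X';\R)\bigr)/\langle[F]-[F']\rangle.$$
By Mayer--Vietoris, the subspace of $H_2(X'';\R)$ coming from the two exteriors maps to $V$. Applying the formula to $X$, $X'$, and $X''$, we find that the image of $\SW_{X''}$ in $\Z[V]$ is $\pm(\tau-\tau^{-1})^2\SW_X\SW_{X'}$. Both summands inject into $V$, and $\mathbb F_q[V]$ is an integral domain, so this image is nonzero modulo $q$.
\end{proof}

\subsection{Open 4-manifolds}\label{2.2}
We need one auxiliary manifold. Let $k$ be the sixth iterated untwisted positive Whitehead double of the right-handed trefoil. Let $N$ be obtained from $B^4$ by attaching a $0$-framed 2-handle along $k$ and a $(-2)$-framed 2-handle along its meridian. Define $N'$ in the same way from the right-handed trefoil itself.

Both knots have Legendrian representatives with $\operatorname{tb}=1$ \cite{Rudolph, AM}, so $N\natural N'$ is a Stein domain \cite[Theorem~11.2.2]{GS}. By \cite{LM}, it embeds in a closed symplectic manifold $X_N$. Since $N$ and $N'$ have hyperbolic intersection forms, $X_N$ is admissible. It contains an essential torus disjoint from $N$, namely the capped Seifert surface in $N'$.

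\begin{defn}
Let $M$ be an open 4-manifold. A prime $q$ \textit{divides} $M$ if there is a compact $C\subset M$ such that $\SW_X\equiv0\pmod q$ for every admissible $X$ containing disjoint copies of $N$ and of a neighborhood of $C$. We call $M$ \textit{null} if the same holds with the conclusion $\SW_X=0$.
\end{defn}

\begin{defn}
Let $T\subset M$ be a null-homologous torus. Let $\gamma',\gamma''\in H_1(\partial\nu T)$ be primitive classes whose integer span contains the meridian. If $M'$ and $M''$ are the corresponding surgeries on $T$, we say that $M$ \textit{resolves} into $M'$ and $M''$.

For a class $\A$ of open 4-manifolds, $\langle\A\rangle$ denotes the smallest class that contains $\A$ and all null manifolds, and contains every manifold that resolves into two of its members.
\end{defn}

\begin{lem}\label{lem:resolve}
Let $X$ be admissible, and let $X'$ and $X''$ be obtained by two such surgeries on a null-homologous torus $T\subset X$. Then $X'$ and $X''$ are admissible, and essential surfaces disjoint from $T$ remain essential in both. If $\SW_X\neq0$, then $\SW_{X'}\neq0$ or $\SW_{X''}\neq0$.
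\end{lem}

\begin{proof}
Every class in $H_2(X;\R)$ is represented in the complement of $T$, which gives the first two claims. The last one follows from (S3) and the remark after it.
\end{proof}

A \textit{word} is a finite sequence of pairs $(\ell,\epsilon)\in\N\times\{0,1\}$, and $s(\ell,\epsilon)$ denotes the word $s$ with one pair appended. We fix pairwise disjoint infinite sets of primes $\Pi_s$, one for each word $s$.

\begin{defn}\label{def:C}
For a well-founded labeled tree $\Lambda$ and a word $s$, the class $\C(\Lambda,s)$ is defined by recursion on the rank of $\Lambda$. It consists of the open 4-manifolds $M$ such that:
\begin{enumerate}
\item every prime in $\Pi_s$ divides $M$;
\item whenever $\Lambda'$ is the subtree at an $\ell$-child of the root of $\Lambda$,
$$M\in\bigl\langle\C(\Lambda',s(\ell,0))\cup\C(\Lambda',s(\ell,1))\bigr\rangle.$$
\end{enumerate}
\end{defn}

Suppose that $M$ is an open subset of $M_1$. A prime dividing $M$ divides $M_1$, nullity passes from $M$ to $M_1$, and a resolution of $M$ extends to one of $M_1$. By induction, the classes $\C(\Lambda,s)$ and $\langle\C(\Lambda,s)\rangle$ are therefore \textit{monotone}: if they contain $M$, they contain $M_1$.

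\section{The pieces}\label{sec:pieces}

A \textit{piece} is a compact 4-manifold with disjoint oriented framed knots in its boundary. At most one of these is called the \textit{input}, and the others are \textit{outputs}. We use the same names for their tubular neighborhoods, and we assemble pieces by gluing outputs to inputs. The 2-handle $h=D^2\times D^2$ is a piece with no outputs, and attaching it is called \textit{capping}. A framed knot \textit{bounds} if it is the boundary of a smoothly embedded disc inducing its framing.

\subsection{Six kinds of pieces}
Let $\Sigma_{g,n}$ be the surface of genus $g$ with $n$ boundary components. Products carry their product framings.

\begin{itemize}
\item $J=S^1\times B^3$, with an input and two outputs of the form $S^1\times\{\mathrm{pt}\}$.
\item $Y=\Sigma_{0,3}\times D^2$, whose input and two outputs are the components of $\partial\Sigma_{0,3}\times\{0\}$.
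\item $G=\Sigma_{1,1}\times D^2$, with input $\partial\Sigma_{1,1}\times\{0\}$ and outputs $u\times\{-1\}$ and $v\times\{1\}$. Here $u$ and $v$ are simple closed curves meeting once.
\item $K$ is obtained from $G$ by attaching a $(-1)$-framed 2-handle along $v$. Its output is $u$.
\item $O$ is obtained by gluing $\Sigma_{0,4}\times D^2$ to $B^4$, identifying one boundary circle with a $(+1)$-framed unknot. It has three outputs and no input.
\end{itemize}

In the usual Kirby diagram of $G$, the input and the two dotted circles form the Borromean rings, and the outputs are $0$-framed meridians of the dotted circles. Canceling one 1-handle shows that $K\cong(S^1\times D^2)\times[0,1]$, with a Whitehead curve at level $0$ as input and the core at level $1$ as output. Thus $K$ is a kinky handle with one double point. A chain of $n$ copies of $K$ has the same description with an $n$-fold iterated Whitehead curve, and an infinite chain is a Casson handle.

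The sixth kind depends on a knot exterior $P\subset S^3$ and a properly embedded arc $\alpha\subset P$, both to be chosen in Proposition~\ref{prop:fit}. Let $U_0=P\times[-1,1]$. Its input is the boundary of the disc $\alpha\times[-1,1]$, framed by that disc. Its output is a meridian $y\subset\partial P\times\{0\}$ missing $\alpha$, framed by $\partial P$.

Let $P'\subset P$ be the complement of a collar, and consider the torus $\partial P'\times\{0\}$. On the boundary of its neighborhood, let $x$ be its meridian, and let $\lambda$ be the longitude of the knot, pushed into $P'\times\{0\}$. For $p\in\Z$, we define $U_p$ to be the surgery on this torus that kills $x+p\lambda$. We write $U_\infty$ for the surgery that kills $\lambda$.

\begin{lem}\label{lem:U}
\leavevmode
\begin{enumerate}
\item The input of $U_0$ bounds in $U_0$.
\item For $p\in\Z$ we have $H_2(U_p)=0$. Capping the output of $U_p$ gives $B^4$, and the input becomes a $0$-framed slice knot.
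\item Suppose $U_\infty$ lies in a 4-manifold and its output bounds outside $U_\infty$. Then that manifold contains a sphere of square zero which meets a closed surface algebraically once.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) holds by definition. For (2), capping $U_0$ gives the product of an interval with $P\cup(\text{meridional 2-handle})=B^3$, so the case $p=0$ follows from (1). Now cut the exterior of the torus along $\partial P'\times[0,1]$ and reglue with $p$ full rotations in the direction of $\lambda$. This carries $x$ to $x+p\lambda$. As in \cite{Gompf17}, we obtain a diffeomorphism $U_p\cong U_0$ whose boundary restriction is supported near $\partial P'\times\{1\}$. It extends over the cap. The input is sent to its image under a diffeomorphism of $S^3$, which is an equivalent framed knot.

For (3), the core torus of $U_\infty$ contains a curve parallel to $y$. This curve is joined to the output by an annulus running through $(P\setminus P')\times\{0\}$. The framings at the two ends agree, since both are invariant under rotation in the direction of $y$. So we can compress the core torus to a sphere in the same homology class. A Seifert surface in $P'\times\{0\}$, capped by the meridian disc of the surgery, meets the core once.
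\end{proof}

\begin{lem}\label{lem:handle}
Consider a union of pieces of the kinds $J,Y,G,K$, and $U_p$ with $p\in\Z$, glued along a possibly infinite rooted tree. Its interior, together with its first input, embeds in $h$, with the input going to the attaching region.
\end{lem}

\begin{proof}
It suffices to embed each piece, with all its outputs capped, in $h$ relative to the input. We can then embed the next pieces in the caps, and continue. For $Y$, $G$, and $K$, the capped piece is $h$ itself. For $J$, we use two parallel copies of the core of $h$. For $U_p$, we identify the capped piece with a small ball in the interior of $h$. By Lemma~\ref{lem:U}(2), a framed concordance joins its input to the attaching circle, and we add a neighborhood of this concordance.
\end{proof}

\subsection{Embeddings in closed 4-manifolds}

\begin{defn}
A piece $Q$ \textit{fits} in an admissible manifold $X$ if there is an embedding $Q\subset X$ with the following data. For each input or output, there is an essential torus disjoint from $Q$, and an annulus joining the knot to a nonseparating curve on this torus. The annulus carries the framing of the knot to the framing given by the torus. The tori are disjoint, the annuli are disjoint, and the interiors of the annuli miss $Q$ and all the tori.
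\end{defn}

Suppose that $Q$ fits in $X$, that $Q'$ fits in $X'$, and that an output of $Q$ is glued to the input of $Q'$. We can choose a torus sum along the corresponding tori so that the two framed annuli match. By Lemma~\ref{lem:sum}, the union $Q\cup Q'$ fits in this sum.

\begin{prop}\label{prop:fit}
For a suitable choice of $(P,\alpha)$, each of the following fits in an admissible manifold whose invariant $\SW$ is nonzero modulo every prime $q$:
\begin{enumerate}
\item $J$, and $Y$ with either output capped;
\item $O$, where the manifold also contains a copy of $N$ disjoint from all the data;
\item $G$ and $K$;
\item $U_p$ for $p\geq1$, where we exclude the primes $q$ that divide $p$.
\end{enumerate}
\end{prop}

\begin{proof}
We use some standard facts about an elliptic K3 surface \cite{GS}. The complement of a regular fiber is simply connected. Every nonseparating curve on the fiber is a vanishing cycle, so it bounds a disc in the complement with framing $-1$ relative to the fiber.

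(1) The capped $Y$ is an annulus times $D^2$. Both pieces fit in K3, inside a neighborhood $T^2\times D^2$ of a fiber, using parallel fibers as the tori.

(2) The piece $O$ is a disc bundle over a pair of pants, with Euler number $1$ relative to its outputs. In $T^2\times D^2\subset\mathrm{K3}$, take curves of slopes $(1,0)$ and $(0,1)$ in two fibers. A band move at their crossing gives an embedded pair of pants joining them to a curve of slope $(1,1)$ in a third fiber. Adding three vanishing discs gives a closed class of even square, so the relative Euler number is odd. After reflecting $D^2$ it is positive, and after blowing up points of the surface it equals $1$. Finally, we take a torus sum with $X_N$ along a fourth fiber, and apply (S1) and Lemma~\ref{lem:sum}.

(3) Let $T^4$ have coordinates $x,y,z,t\in\R/\Z$ and symplectic form $dy\wedge(dx+dz+dt)+dz\wedge dt$. The tori
\begin{align*}
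T&=\{z=t=0\}, & T'&=\{x=\tfrac12,\ z=\tfrac12\},\\
T_+&=\{x=\tfrac14,\ t=\tfrac12\}, & T_-&=\{x=-\tfrac14,\ z=\tfrac12\}
\end{align*}
are disjoint and symplectic. Let $B$ be the symplectic sum \cite{Gompf95} of $T^4$ with one K3 surface along each of $T_+$ and $T_-$, using the product framings. It is admissible. Let $F\subset B$ be the torus $\partial\nu T_+\cap\{y=0\}$.

The tori $T$, $T'$, and $F$ are essential, because each meets a closed surface algebraically once. For $T$, this is the torus $\{x=y=0\}$. For $T'$, it is the torus $\{y=0,\ t=\frac14\}$, punctured at $T_-$ and closed up on the K3 side. For $F$, we sweep a $y$-circle along a path from $\partial\nu T_+$ to $\partial\nu T_-$ and close up both ends on the K3 sides. The last two surfaces can be taken disjoint from $T$.

The surface $\{y=0,\ z=\frac14\}\setminus\nu T_+$ is a punctured torus with boundary on $F$. Decreasing $z$ carries its curve $\{t=0\}$ to $T$, and increasing $z$ carries its curve $\{x=\frac12\}$ to $T'$. All framings are given by constant vector fields, so $G$ fits in $B$. Summing with K3 along $T'$ and using a vanishing disc, we obtain a manifold in which $K$ fits.

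(4) Let $\lambda$ be the meridian of $T$, and let $B_p$ be the surgery on $T\subset B$ that kills $x+p\lambda$. The tori $T'$ and $F$ remain essential in $B_p$. In $B_0$, the new piece is $D^2\times S^1_y\times S^1_\lambda$, and $x$ is the angular coordinate of $D^2$. Extend the hypersurface $\{x=0\}\setminus\nu T$ radially to the core torus. This gives a copy of $S^1_y\times\Sigma_{1,1}$ bounded by the core. It contains the curves
$$c_+=\{x=0,\ y=\tfrac13,\ t=\tfrac12\},\qquad c_-=\{x=0,\ y=\tfrac23,\ z=\tfrac12\}.$$
Move $c_\pm$ in the direction $\pm x$ until it reaches $\partial\nu T_\pm$, and add a vanishing disc. We obtain two disjoint discs that meet the hypersurface only in their boundaries.

Let $P'$ be the result of ambient surgery along these discs. It is obtained from $S^1_y\times\Sigma_{1,1}$ by Dehn surgeries on $c_+$ and $c_-$, with coefficients $\pm1$ relative to the pages. So $P'$ is a punctured torus bundle whose monodromy is a product of two Dehn twists, of some signs, along curves that meet once. Hence it is the exterior of a trefoil or of the figure-eight knot, with meridian $y$ and longitude $\lambda$. It misses $F$ and $T'$. We take $U_0=P\times[-1,1]$ to be a thin neighborhood of $P'$. Then $U_p\subset B_p$ for all $p$.

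Next, remove $\nu T$ and $\nu T_+$ from the torus $\{y=z=0\}$, and add two meridian discs of the core of $B_0$. The result is a disc $D$ with boundary on $F$. Its normal bundle is spanned by the $y$- and $z$-directions, so it induces the same framing as $F$. It meets $P'$ transversely in a single arc, lying in $\{x=0\}$, and this arc defines $\alpha$. The annulus $D\setminus U_0$ joins the input to $F$. The annulus $\{x=\frac12,\ t=0,\ 0\leq z\leq\frac12\}\setminus\nu T$, extended radially, joins the output to $T'$ and misses $D$. Its framings are constant. Thus $U_p$ fits in $B_p$.

Compressing $F$ along $D$ gives an essential sphere of square zero in $B_0$, so $\SW_{B_0}=0$. By (S3), we have $S(x+p\lambda)=\pm p\,S(\lambda)$. Since $B$ is symplectic and $T$ meets a torus once, $S(\lambda)$ has a coefficient $\pm1$. Hence $\SW_{B_p}$ is nonzero modulo every prime not dividing $p$.
\end{proof}

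\section{The manifolds \texorpdfstring{$R_\Gamma$}{R}}\label{sec:R}

\subsection{Topological cocores}
Let $u_j,v_j$, for $1\leq j\leq m$, be standard curves on $\Sigma=\Sigma_{m,1}$, with the $j$th pair lying in a punctured torus $\Sigma_j$. Let $H_m$ be the piece $\Sigma\times D^2$ with caps along the curves $v_j\times\{1\}$. Its input is $\partial\Sigma\times\{0\}$, and its outputs are the curves $u_j\times\{-1\}$. By a \textit{fiber} of $H_m$ we mean a disc $\{\mathrm{pt}\}\times D^2$ over a point outside the $\Sigma_j$.

Deleting a fiber turns $H_m$ into a boundary sum of collars of its input and outputs. The following lemma lets us do this topologically while keeping a smooth connection between them.

\begin{lem}\label{lem:cocore}
Let $w$ be a seventh iterated untwisted Whitehead double of the input of $H_m$, with any choice of clasps. There are a disc $\Delta\subset H_m$ and a compact set $\Omega\subset\Sigma\times D^2$, disjoint from $\Delta$, such that:
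\begin{enumerate}
\item $\Delta$ is the image of a fiber under a homeomorphism of $H_m$ fixing the boundary;
\item when the outputs are capped, $w$ bounds in the union of $\Omega$ and the new caps.
\end{enumerate}
\end{lem}

\begin{proof}
Regard the fiber as $[-1,1]^2$, and let $D_-=[-1,0]\times[-1,1]$ be the half adjacent to the outputs. Then $H_m$ is the product of an interval with $\Sigma\times[-1,1]\cup(\text{3-dimensional 2-handles})$. Turning these handles upside down identifies $H_m$ with $h\cup(\text{$m$ 1-handles})$. In this description, each $\Sigma_j$ is replaced by a disc $D_j\subset D^2\setminus\{0\}$, and the product structure is unchanged away from these discs. We may assume that $\Sigma_j\times D_-$ lies in the union of the $j$th 1-handle and the \textit{box} $D_j\times D_-$. The cocore of $h$ is a fiber.

The knot $w$ is unknotted in $\partial h$, so it bounds a smooth unknotted disc $E\subset h$. We make $E$ transverse to the cocore. After a further isotopy, $E$ meets $D'\times D^2$ in finitely many sheets $D'\times\{\zeta_i\}$. Here $D'$ is a disc containing $0$ and the $D_j$, and the points $\zeta_i$ lie in the interior of $D_-$.

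Let $\Omega$ be the union of the sets $\Sigma_j\times D_-$ with the part of $E$ outside the boxes. Once $u_j$ is capped, the surfaces $\Sigma_j\times\{\zeta_i\}$ compress to disjoint parallel discs with the product framing. These replace the discs $D_j\times\{\zeta_i\}$ in $E$, which proves (2).

The Whitehead link is symmetric. Applying this seven times, we see that the belt circle of $h$ is a seventh iterated Whitehead double of a meridian of $w$. Let $c$ be the sixth double in this sequence. Then $h\setminus\nu E\cong S^1\times B^3$ is a six-stage Casson tower with attaching circle $c$. By Freedman's reembedding theorem and his theorem on Casson handles \cite{Freedman}, such a tower contains a topological 2-handle attached along $c$ (see also \cite{CP}). Let $\Delta_0$ be its core. Let $\Delta$ be an unknotted disc in this 2-handle, bounded by the Whitehead double of $c$. Then $\Delta$ is locally flat, it misses $E$, and its boundary is the belt circle.

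We now compute $\pi_1(h\setminus\Delta)$. The complement of $\Delta$ in $\nu\Delta_0$ has fundamental group $\Z$. The meridian of $\Delta_0$ is trivial in this group, since the Whitehead curve has winding number zero. That meridian normally generates $\pi_1(h\setminus\nu\Delta_0)$. By van Kampen's theorem, $\pi_1(h\setminus\Delta)\cong\Z$.

Next we move $\Delta$ off the boxes. Choose an arc $\delta\subset D_-$ that passes through every $\zeta_i$ and ends on the boundary of the fiber, and choose points $d_j\in D_j$. By general position, an isotopy supported away from $E\cup\partial h$ moves $\Delta$ off the arcs $\{d_j\}\times\delta$. So $\Delta$ misses thin product neighborhoods of these arcs. We expand those neighborhoods to the boxes, first in the fiber direction and then in the base direction. This can be done by an isotopy of $h$ that preserves $E$ and fixes the attaching region and the belt circle. Afterwards, $\Delta$ misses $\Omega$.

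Finally, two locally flat discs in $B^4$ with the same boundary, whose complements both have fundamental group $\Z$, are ambiently isotopic relative to the boundary \cite{ConwayPowell}. Applying this to $\Delta$ and the cocore gives (1).
\end{proof}

\subsection{The construction}
Let $\Gamma$ be a labeled tree. For a node $g$ and a word $s$, we define a tree of pieces $\B(g,s)$ as follows.

It begins with a copy of $U_1$, which we say has \textit{type} $(g,s)$. This is followed by a chain of seven copies of $K$, and then by an infinite chain of copies of $J$. We call the unused outputs of the latter chain \textit{slots}. We attach a Casson handle to the first slot. We index the remaining slots by the children of $g$ and the primes in $\Pi_s$, and attach a \textit{gate} to each. A gate is a copy of $G$, with a Casson handle attached to $v$ and a copy of $Y$ attached to $u$. The two outputs of $Y$ are continued in one of two ways.
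\begin{itemize}
\item At the gate of an $\ell$-child $g'$, we attach $\B(g',s(\ell,0))$ and $\B(g',s(\ell,1))$.
\item At the gate of a prime $q$, we attach two copies of $U_q$, each followed by a Casson handle.
\end{itemize}
Every Casson handle here is an infinite chain of copies of $K$.

Now attach a copy of $G$ to each output of $O$. To each of these three copies, attach a Casson handle along $v$ and a copy of $\B(g_0,\emptyset)$ along $u$, where $g_0$ is the root of $\Gamma$. Let $Z_\Gamma$ be the interior of the resulting union.

By \cite{Freedman}, $Z_\Gamma$ is homeomorphic to the manifold in which these Casson handles are replaced by caps, and the homeomorphism is the identity elsewhere. After this replacement, the beginning of each gate is a copy of $H_1$. Likewise, $O$ and its three copies of $G$ become $B^4\cup H_3$. We apply Lemma~\ref{lem:cocore} to each of these.

For the gates, $w$ is the iterated Whitehead curve determined by seven copies of $K$. We use the same disc $\Delta$, and the same homeomorphism of the Casson handle, in every gate. For $H_3$, recall that one of the two $(+1)$-twisted doubles of the unknot is the left-handed trefoil. So we can choose the clasps in such a way that $w\subset\partial B^4$ is the mirror of the knot $k$ from Section~\ref{2.2}. The discs $\Delta$ give a locally finite family of closed subsets of $Z_\Gamma$. We define $R_\Gamma$ to be their complement, with the smooth structure it inherits from $Z_\Gamma$.

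The manifold $R_\Gamma$ is glued from copies of countably many fixed pieces by fixed maps. The gluing pattern can be read off from an enumeration of $\Gamma$, so the map $\Gamma\mapsto R_\Gamma$ is Borel.

\begin{prop}\label{prop:top}
The manifold $R_\Gamma$ is homeomorphic to $\R^4$, and it embeds smoothly in the complement of a ball in $\CP^2$. Isomorphic labeled trees give diffeomorphic manifolds.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:cocore}(1), we do not change the homeomorphism type if we replace the Casson handles by caps and each $\Delta$ by a fiber. Each $H_m$ then becomes a boundary sum of collars of its input and outputs. The piece $Y$ is a boundary sum of collars of its two outputs. A chain of seven copies of $K$, followed by finitely many copies of $J$ with the first slot capped, is a 2-handle. By Lemma~\ref{lem:U}(2), each $U_p$ together with the 2-handle that follows it is a 4-ball.

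Attaching a collar along a solid torus does not change a manifold. Hence every compact subset of $R_\Gamma$ lies in the interior of a finite boundary sum of 4-balls along a tree. So $R_\Gamma$ is an increasing union of open 4-cells, and it is homeomorphic to $\R^4$ by \cite{Brown}.

By Lemma~\ref{lem:handle}, $Z_\Gamma$ embeds in $O$ with its outputs capped. This is the disc bundle of Euler number $1$ over $S^2$, which proves the second claim.

An isomorphism of labeled trees matches the gates of each $\B(g,s)$ with those of its image. It remains to realize an arbitrary permutation of slots by a diffeomorphism. The interior of an infinite chain of copies of $J$, together with its open input and slots, has the form $S^1\times\Theta$. Here $\Theta$ is the open upper half-space in $\R^3$, together with small open discs about the points $(n,0)$, $n\in\N$, of the boundary plane. Given a permutation $\pi$ of $\N$, three shears of the plane move these discs by the translations
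$$(n,0)\mapsto(n,n)\mapsto(\pi(n),n)\mapsto(\pi(n),0).$$
Their composition, multiplied by the identity in the remaining directions, is the required diffeomorphism.
\end{proof}

\section{Recovering the tree}\label{sec:recover}

We now compare $\Gamma$ with the trees $\Lambda$ for which $R_\Gamma\in\langle\C(\Lambda,\emptyset)\rangle$. One direction uses spheres, and the other uses the closed manifolds of Proposition~\ref{prop:fit}.

\begin{prop}\label{prop:lower}
If $\Lambda$ is a well-founded subtree of $\Gamma$ containing the root, then $R_\Gamma\in\langle\C(\Lambda,\emptyset)\rangle$.
\end{prop}

\begin{proof}
Let $M$ be obtained from $R_\Gamma$ by changing finitely many pieces $U_p$ to $U_0$ or $U_\infty$. Suppose that a piece of type $(g,s)$, with $g\in\Lambda$, has been changed to $U_\infty$, and that nothing beyond it has been changed. We claim that $M\in\C(\Lambda_g,s)$, where $\Lambda_g$ is the subtree at $g$. The proof is by induction on the rank of $\Lambda_g$.

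Consider a gate attached to one of the slots that follow this piece. Two copies of some $U_p$ are attached to the gate, and their core tori are null-homologous by Lemma~\ref{lem:U}(2). Changing the first copy to $U_\infty$ or $U_0$ resolves $M$ into manifolds $M_\infty$ and $M_0$. Changing the second copy then resolves $M_0$ into $M_{0\infty}$ and $M_{00}$.

In $M_{00}$, both outputs of $Y$ bound, by Lemma~\ref{lem:U}(1). Hence the output $u$ of $G$ bounds. By Lemma~\ref{lem:cocore}(2), the curve $w$ in the slot bounds a disc missing $\Delta$. A framed annulus through the copies of $J$ and $K$ joins $w$ to the output of $U_\infty$. By Lemma~\ref{lem:U}(3) and (S2), the manifold $M_{00}$ is null.

Suppose that the gate belongs to a prime $q\in\Pi_s$. Let $X$ be admissible and contain a sufficiently large compact subset of $M$, and let $X_0$ and $X_{00}$ be the corresponding surgeries. Then $\SW_{X_{00}}=0$. We apply the relation $S(x+q\lambda)=\pm S(x)\pm q\,S(\lambda)$ to the second torus and then to the first. It shows that $q$ divides $\SW_{X_0}$, and then that $q$ divides $\SW_X$. So $q$ divides $M$.

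Suppose instead that the gate belongs to an $\ell$-child $g'\in\Lambda$. By induction, $M_\infty\in\C(\Lambda_{g'},s(\ell,0))$ and $M_{0\infty}\in\C(\Lambda_{g'},s(\ell,1))$. This gives condition (2) of Definition~\ref{def:C} and proves the claim.

Finally, we resolve $R_\Gamma$ along the three pieces of type $(g_0,\emptyset)$ in turn. We obtain three manifolds covered by the claim, and a fourth one, $M_{000}$, in which all three pieces are $U_0$. It remains to show that $M_{000}$ is null.

By Lemma~\ref{lem:cocore}(2), the mirror of $k$ bounds a disc outside a 4-ball in $M_{000}$. The resulting homology class is zero, because the three surgeries preserve the homology of $R_\Gamma$. Let $X$ contain this ball, this disc, and a null-homology, all disjoint from a copy of $N$. Join the ball to the 0-handle of $N$ by a tube that misses the disc and the core of the 2-handle on $k$. In the resulting ball, the split union of $k$ and its mirror bounds an annulus, coming from $k\times I\subset S^3\times I$. This annulus and the two discs form a sphere representing the class of the $0$-framed handle of $N$. That class has square zero and is essential, so $\SW_X=0$.
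\end{proof}

For the other direction, we fix the manifolds and embeddings provided by Proposition~\ref{prop:fit} and Lemma~\ref{lem:handle}. A \textit{state} $\sigma$ is a finite connected set of pieces of $Z_\Gamma$ containing $O$ and its three copies of $G$, together with a choice of one \textit{closed} output for each copy of $Y$ in $\sigma$. We require that $\sigma$ contain no piece beyond a closed output.

Let $Z_\sigma\subset Z_\Gamma$ be the open set formed by the pieces of $\sigma$ and everything beyond the closed outputs. Let $X_\sigma$ be the torus sum of the closed manifolds associated to the pieces of $\sigma$, where the closed outputs are capped. Embedding what lies beyond each closed output in its cap, we obtain an embedding
$$Z_\sigma\sqcup N\hookrightarrow X_\sigma.$$
Adding one piece to $\sigma$ changes $X_\sigma$ by a torus sum away from the image, and extends the embedding.

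A piece is \textit{live} if it lies in $\sigma$ or is attached to an output of $\sigma$ that is not closed. Let $A_\sigma(s)$ be the finite set of nodes $g$ such that some live piece has type $(g,s)$. An enlargement $\sigma'$ of $\sigma$ \textit{avoids} $s$ if it has no new live piece whose type involves $s$. In that case $A_{\sigma'}(s)=A_\sigma(s)$.

Suppose that $M$ is obtained from $R_\Gamma$ by finitely many successive torus surgeries. We assume that they all take place in $R_\Gamma\cap Z_\sigma$, as modified by the earlier ones, and that each torus is null-homologous there. Let $M_\sigma\subset M$ be the modified open set, and let $X_\sigma(M)$ be the result of the same surgeries on $X_\sigma$. By Lemma~\ref{lem:resolve}, $X_\sigma(M)$ is admissible, and the tori of its unused outputs are essential. It contains $M_\sigma\sqcup N$. We say that $\sigma$ \textit{detects} $M$ if $\SW_{X_\sigma(M)}\neq0$.

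\begin{lem}\label{lem:extend}
Suppose that $\sigma$ detects $M$, and let $s$ be a word.
\begin{enumerate}
\item Every compact subset of $M$ lies in $M_{\sigma'}$ for some enlargement $\sigma'$ avoiding $s$.
\item Every enlargement $\sigma'$ detects $M$. If $\SW_{X_\sigma(M)}$ is nonzero modulo a prime $q$ and no copy of $U_q$ is added, then $\SW_{X_{\sigma'}(M)}$ is nonzero modulo $q$.
\item If $M\in\langle\A\rangle$, then some enlargement avoiding $s$ detects a member of $\A$.
\end{enumerate}
\end{lem}

\begin{proof}
A compact set meets finitely many pieces. We add pieces along the paths leading to these, stopping at closed outputs. When we add a copy of $Y$, at most one of its outputs is attached to a piece whose type involves $s$. If there is such an output, we close it, and otherwise we close either one. This proves (1).

The second sentence of (2) follows from Lemma~\ref{lem:sum} and Proposition~\ref{prop:fit}. The first follows from the second by taking $q$ large.

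For (3), note that a detected manifold is not null, by (1) and (2). We use induction on the number of resolutions needed to show that $M\in\langle\A\rangle$. If $M$ resolves into $M'$ and $M''$, choose $\sigma'$ by (1) so that the torus is null-homologous in $M_{\sigma'}$. By (2) and Lemma~\ref{lem:resolve}, $\sigma'$ detects $M'$ or $M''$.
\end{proof}

\begin{prop}\label{prop:upper}
If $\sigma$ detects $M$ and $M\in\C(\Lambda,s)$, then $\Lambda\preceq A_\sigma(s)$.
\end{prop}

\begin{proof}
Suppose first that $A_\sigma(s)$ is empty. Since $\Pi_s$ is infinite, $\SW_{X_\sigma(M)}$ is nonzero modulo some $q\in\Pi_s$. Every copy of $U_q$ lies beyond a piece whose type involves $s$, so an enlargement avoiding $s$ contains no such copy. By Lemma~\ref{lem:extend}(1) and (2), $q$ does not divide $M$. This contradicts $M\in\C(\Lambda,s)$. Thus $A_\sigma(s)$ is nonempty.

We continue by induction on the rank of $\Lambda$. Let $\Lambda'$ be the subtree at an $\ell$-child of the root. By Lemma~\ref{lem:extend}(3), some enlargement $\sigma'$ avoiding $s$ detects a member of $\C(\Lambda',s(\ell,\epsilon))$, for some $\epsilon$. By induction, $\Lambda'\preceq A_{\sigma'}(s(\ell,\epsilon))$. Every piece between $O$ and a live piece is itself live. So each element of $A_{\sigma'}(s(\ell,\epsilon))$ is an $\ell$-child of an element of $A_{\sigma'}(s)=A_\sigma(s)$, as required.
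\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm3}]
We first show that $R_\Gamma$ does not embed in the complement of a ball in $\overline{\CP^2}$. If it did, then $R_\Gamma\sqcup N$ would embed in the symplectic manifold $X_N\#\overline{\CP^2}$. Apply Proposition~\ref{prop:lower} to the one-point tree, and then use Lemma~\ref{lem:resolve} repeatedly. We obtain a manifold $M$, null or divisible by every prime in $\Pi_\emptyset$, such that $M\sqcup N$ embeds in a single admissible manifold with $\SW\neq0$. This is impossible, because $\Pi_\emptyset$ is infinite.

In particular, $R_\Gamma$ is exotic. In view of Proposition~\ref{prop:top}, it also follows that every embedding of $R_\Gamma$ in $R_{\Gamma'}$ preserves orientation, and only part (2) remains to be proved.

Suppose that $\Gamma$ is well-founded and that such an embedding exists. By Proposition~\ref{prop:lower} and monotonicity, $R_{\Gamma'}\in\langle\C(\Gamma,\emptyset)\rangle$. Every state of $Z_{\Gamma'}$ detects $R_{\Gamma'}$, by Lemma~\ref{lem:sum} and Proposition~\ref{prop:fit}. By Lemma~\ref{lem:extend}(3), some state $\sigma$ detects a member of $\C(\Gamma,\emptyset)$. Proposition~\ref{prop:upper} now gives $\Gamma\preceq A_\sigma(\emptyset)$, and this set consists of the root of $\Gamma'$.
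\end{proof}

\section{Complexity of the classification}\label{sec:complexity}

What remains is to choose suitable trees. For Theorem~\ref{thm1}, we use the standard trees of descending sequences.

\begin{proof}[Proof of Theorem~\ref{thm1}]
For a countable linear order $L$, let $\Gamma(L)$ be the tree of finite sequences $((a_1,n_1),\dots,(a_r,n_r))$, where $a_1>\dots>a_r$ in $L$ and $n_i\in\N$. All edges are labeled $0$. Let $L+1$ denote $L$ with a new greatest element. We assign to $L$ the pair $R_{\Gamma(L)}$, $R_{\Gamma(L+1)}$.

If $L$ is a well-order of type $\beta$, then the two trees have ranks $\beta$ and $\beta+1$. By induction, $\Lambda\preceq A$ implies that the rank of $\Lambda$ is at most the largest rank of an element of $A$. So $\Gamma(L+1)\not\preceq\Gamma(L)$, and the two manifolds are not diffeomorphic.

If $L$ is not a well-order, let $W$ be its largest well-ordered initial segment. This is also the largest well-ordered initial segment of $L+1$, and its complement has no least element. In either tree, call a node \textit{wild} if it is the root or if $a_r\notin W$. Every wild node has infinitely many wild children. For each $a\in W$, it also has infinitely many children with last entry $a$, whose subtrees depend only on $a$. It has no other children. We can therefore build an isomorphism $\Gamma(L)\to\Gamma(L+1)$ one level at a time, so the two manifolds are diffeomorphic.

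The linear orders on $\N$ that are not well-orders form a complete analytic set \cite{Kechris}, which gives the last assertion.
\end{proof}

For Theorem~\ref{thm2}, recall the back-and-forth relations between finite tuples in countable graphs. We write $\bar a\equiv_0\bar b$ if $a_i\mapsto b_i$ is a partial isomorphism. We write $\bar a\equiv_\beta\bar b$ if, in addition, for every $\gamma<\beta$, each one-point extension of either tuple is $\equiv_\gamma$ to a one-point extension of the other. These relations are Borel for countable $\beta$, they become finer as $\beta$ increases, and they pass to subtuples. Two graphs are \textit{$\beta$-equivalent} if their empty tuples are.

\begin{lem}\label{lem:code}
For each countable ordinal $\rho$, there is a Borel map $\G\mapsto\Gamma_\rho(\G)$ from graphs on $\N$ to well-founded labeled trees, which sends isomorphic graphs to isomorphic trees. If $\Gamma_\rho(\G)\preceq\Gamma_\rho(\G')$ and $\Gamma_\rho(\G')\preceq\Gamma_\rho(\G)$, then $\G$ and $\G'$ are $\rho$-equivalent.
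\end{lem}

\begin{proof}
We use a fixed countable set of labels, identified with $\N$. For $\beta\leq\rho$ and an $n$-tuple $\bar a$ in $\G$, we define a tree $\Lambda_\beta(\bar a)$ recursively. For each $\gamma<\beta$ and each tuple $\bar c$ in $\G$, its root has an edge leading to a copy of $\Lambda_\gamma(\bar c)$. The label of this edge records $\gamma$, the $\equiv_0$-class of $\bar c$, and the set of index sequences $(i_0,\dots,i_n)$ for which $(c_{i_0},\dots,c_{i_n})$ is $\equiv_\gamma$ to a one-point extension of $\bar a$. The root of $\Gamma_\rho(\G)$ has an edge leading to each $\Lambda_\beta(\bar a)$, labeled by $\beta$ and the $\equiv_0$-class of $\bar a$. This construction is Borel and respects isomorphisms.

Assume both inequalities. We prove the following two statements by induction on $\beta\leq\rho$, together with the versions in which $\G$ and $\G'$ are exchanged.
\begin{enumerate}
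\item[(a$_\beta$)] Let $\bar a$ lie in $\G$, and let $\bar b_1,\dots,\bar b_r$ lie in $\G'$, with each $\bar b_j\equiv_0\bar a$. Suppose $\Lambda_\beta(\bar a)\preceq A$, where $A$ is a set of nodes with subtrees $\Lambda_\beta(\bar b_j)$. Then $\bar a\equiv_\beta\bar b_j$ for some $j$.
\item[(b$_\beta$)] Every tuple in $\G$ is $\equiv_\beta$ to a tuple in $\G'$.
\end{enumerate}
Applying (a$_\beta$) to the edges at the root of $\Gamma_\rho(\G)$ gives (b$_\beta$), and (a$_0$) is immediate.

Suppose that the conclusion of (a$_\beta$) fails. Since there are finitely many $\bar b_j$, a single $\gamma<\beta$ witnesses all the failures. So for each $j$ there is a tuple $\bar c_j$ that is $\equiv_\gamma$ to a one-point extension of exactly one of $\bar a$ and $\bar b_j$. By (b$_\gamma$), we can take $\bar c_j$ in $\G$.

Let $\bar c$ be the concatenation of the $\bar c_j$, and apply Definition~\ref{def:prec} to the edge leading to $\Lambda_\gamma(\bar c)$. By (a$_\gamma$), some $\Lambda_\beta(\bar b_j)$ has an edge with the same label, leading to a tree $\Lambda_\gamma(\bar d)$ with $\bar d\equiv_\gamma\bar c$. The $j$th block of $\bar d$ is $\equiv_\gamma$ to $\bar c_j$. Equality of the labels now says that $\bar c_j$ is $\equiv_\gamma$ to a one-point extension of $\bar a$ if and only if it is $\equiv_\gamma$ to one of $\bar b_j$. This is a contradiction, so (a$_\beta$) holds.

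The lemma is (b$_\rho$) for the empty tuple.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2}]
Let $E$ be a Borel equivalence relation, and let $x\mapsto\G_x$ reduce $E$ to isomorphism of graphs. There is a countable ordinal $\rho$ such that $\G_x$ and $\G_y$ are $\rho$-equivalent only when $xEy$. This is a standard boundedness argument (compare \cite{Friedman}), which we recall.

Consider the linear orders $L$ on $\N$ with the following property. For some pair $(x,y)\notin E$, there are sets $I_a$, $a\in L$, of finite partial isomorphisms from $\G_x$ to $\G_y$, each containing the empty map. For $b<a$, every member of $I_a$ extends to a member of $I_b$ with any prescribed point in its domain or range. These orders form an analytic set, because $E$ is Borel. They are all well-orders, since a descending sequence would produce an isomorphism. If no $\rho$ existed, they would include every well-order on $\N$. But the set of well-orders is not analytic.

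Now assign $R_{\Gamma_\rho(\G_x)}$ to $x$. If $xEy$, then the two trees are isomorphic, so the manifolds are diffeomorphic. Conversely, if the manifolds are diffeomorphic, then Theorem~\ref{thm3} and Lemma~\ref{lem:code} show that $\G_x$ and $\G_y$ are $\rho$-equivalent. Hence $xEy$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor1}]
Let $M\subset\R^4$ be open, connected, and nonempty, and fix a proper ray in $M$. The end sum $M\natural R_\Gamma$ is homeomorphic to $M$, and it does not depend on the choice of ray in $R_\Gamma$ \cite{Gompf85}. It contains a copy of $R_\Gamma$. It is also the complement of a properly embedded line in $M\#R_\Gamma$, so it embeds in $S^4\#R_\Gamma\cong R_\Gamma$. Thus the manifolds $M\natural R_\Gamma$ satisfy (1) and (2) of Theorem~\ref{thm3}, and the two proofs above apply to them.
\end{proof}

\section{Further questions}\label{sec:questions}

Our invariants detect the relation $\preceq$, which is much weaker than isomorphism. Lemma~\ref{lem:code} compensates for this up to any fixed countable ordinal, but the coding depends on the ordinal. Torsion-free abelian groups were in a similar position after \cite{Hjorth, DM}, until Paolini and Shelah \cite{PS} reduced graph isomorphism to their classification. We do not know how to adapt that argument.

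\begin{quest}\label{Q1}
Does isomorphism of countable graphs reduce to diffeomorphism of exotic $\R^4$'s?
\end{quest}

The piece $O$ and the manifold $N$ allow us to begin the resolutions at $R_\Gamma$ itself, without first choosing a torus. The price is that $R_\Gamma$ does not embed in the standard $\R^4$, as we saw in the proof of Theorem~\ref{thm3}.

\begin{quest}
Do Theorems~\ref{thm1} and~\ref{thm2} hold for the exotic $\R^4$'s that are open subsets of the standard $\R^4$? Do they hold for those that admit Stein structures?
\end{quest}

\end{document}
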